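\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{epigraph}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\DeclareMathOperator{\diam}{diam}

\title{The self-avoiding walk on the square lattice\\ is at least diffusive}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the mean-square displacement of a uniformly chosen $n$-step
self-avoiding walk on $\ZZ^2$ is at least $cn$ for every $n$, where $c>0$ is an
absolute constant. The bound follows from a maximal inequality of L\'evy type: the
probability of ever being at distance at least $7r$ from the origin is at most $45$
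times the probability of finishing at distance at least $r$. In particular, the
diameter and the end-to-end distance have comparable moments of every positive
order. The proof rests on an injective reflection principle for planar
self-avoiding walks, obtained by pairing walks greedily along pivot moves.
\end{abstract}

\epigraph{Now, \emph{here}, you see, it takes all the running \emph{you} can do, to
keep in the same place.}{Lewis Carroll, \emph{Through the Looking-Glass}}

\section{Introduction}

A tourist leaves her hotel in a city whose streets form an infinite square grid.
She plans to walk $n$ blocks and refuses to see any intersection twice. Among all
routes that meet this requirement, she picks one at random. How far from the hotel
is she \emph{when she stops}?

Let $W_n$ be the set of her possible routes $\omega=(\omega_0,\dots,\omega_n)$, that
is, the set of $n$-step self-avoiding walks on $\ZZ^2$ with $\omega_0=0$. Let $\P_n$
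be the uniform distribution on $W_n$, let $\E_n$ be the corresponding expectation, and
let $|\cdot|$ be the Euclidean norm. A tourist who did not mind repetition would have
mean-square displacement exactly $n$. Self-avoidance should push her further out, and
$\E_n|\omega_n|^2$ is predicted to grow like $n^{3/2}$. Nevertheless, even the bound
\begin{equation}\label{eqn:goal}
  \E_n|\omega_n|^2\ \ge\ cn \qquad\text{for some $c>0$ and all $n$}
\end{equation}
has been a long-standing open problem \cite{MadrasSlade,BDGS}. Madras \cite{Madras}
proved it with $n^{2/3}$ in place of $n$.

The tourist sees $n+1$ different intersections, so at \emph{some} time her distance
from the hotel is at least of order $\sqrt n$. The difficulty is to rule out that
nearly all routes wander off and then come back. We do so by showing that
\begin{equation}\label{eqn:maximal}
  \P_n\Bigl\{\max_{0\le i\le n}|\omega_i|\ge 7r\Bigr\}\ \le\ 45\,\P_n\{|\omega_n|\ge r\}
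  \qquad\text{for all $n\ge1$ and $r>0$.}
\end{equation}
This gives \eqref{eqn:goal} with $c=1/18000$. We have not tried to optimize the
constants. We do not obtain growth faster than linear, and the argument is confined to
two dimensions.

For simple random walk, an inequality like \eqref{eqn:maximal} comes from reflecting
the path when it first reaches a given height. That map is injective, but it destroys
self-avoidance. Reflecting at the highest point preserves self-avoidance, but that map
is far from injective. We show that when the highest point is visited between the
leftmost and the rightmost points, the time of reflection can be chosen so that both
properties hold.

Section~\ref{sec:flips} sets up the reflections, which we call flips, and proves a
topological lemma saying that two legal flips of the right kinds can be performed
together. Section~\ref{sec:pairing} turns that lemma into an injection.
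Section~\ref{sec:examples} applies the injection to several families of walks. For
bridges, the classical reflection identity survives as an inequality with the same
constants. For the uniform walk, a little more geometry gives \eqref{eqn:goal} and
\eqref{eqn:maximal}; these are Theorem~\ref{thm:main} and Corollary~\ref{cor:main}.
Earlier work is discussed in Section~\ref{sec:literature}. A reader who likes to see
the obstacle before the remedy may wish to look at the staircases of
Section~\ref{sec:staircase} right after the definition of a flip.

\section{Flipping self-avoiding walks}\label{sec:flips}

Fix $n\ge1$. A \emph{path} is an $n$-step nearest-neighbor path in $\ZZ^2$ that starts
at the origin; it need not be self-avoiding. We write $\omega[i,j]$ for the polygonal
curve through $\omega_i,\dots,\omega_j$. Distinct lattice edges can meet only at their
endpoints, so a path is self-avoiding exactly when it traces a simple curve.

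The only outside result that we need is a standard consequence of the Jordan curve
theorem, which we call the \emph{crossing property}: in a closed rectangle, a polygonal
curve joining the left and right sides meets every polygonal curve joining the top and
bottom sides. This remains true, trivially, if the rectangle degenerates to a segment.

\subsection{Heights, shadows and flips}

A \emph{direction} is one of the eight unit vectors whose argument is a multiple of
$\pi/4$. Until the end of Section~\ref{sec:pairing}, fix perpendicular directions $u$
and $v$, and picture $u$ as pointing up. For a path $\omega$, put
\[
  x_i=\omega_i\cdot v \quad\text{and}\quad y_i=\omega_i\cdot u .
\]
We call $y_i$ the \emph{height} at time $i$ and $(x_0,\dots,x_n)$ the \emph{shadow} of
$\omega$. Two times $a<b$ are \emph{anchors} if the shadow attains its minimum at one
of them and its maximum at the other.

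The reflection $z\mapsto z-2(z\cdot u)u$ permutes the four lattice steps. The
\emph{flip} of $\omega$ at time $s$ is the path $\omega^s$ obtained by keeping the
first $s$ steps and reflecting each of the others. Thus $\omega^s$ has the same shadow
as $\omega$, agrees with $\omega$ through time $s$, and satisfies
\begin{equation}\label{eqn:flip}
  \omega^s_i\cdot u=2y_s-y_i\qquad\text{for $i\ge s$.}
\end{equation}
From their action on steps, flips are involutions and commute with each other. We
write $\omega^{st}$ for $(\omega^s)^t=(\omega^t)^s$. If $s<t$, the steps of
$\omega^{st}$ after time $t$ have been reflected twice, so they are the same as those
of $\omega$.

\subsection{Records, floors and summits}

A time $s$ is
\begin{itemize}
\item a \emph{record} of $\omega$ if $y_i\le y_s$ for all $i\le s$;
\item a \emph{floor} of $\omega$ if $y_i\ge y_s$ for all $i\ge s$;
\item a \emph{summit} of $\omega$ if $y_i\le y_s$ for all $i$.
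\end{itemize}
Every summit is a record. The first lemma is the unfolding step of Hammersley and
Welsh~\cite{HW}.

\begin{lemma}\label{lem:unfold}
If $\omega$ is self-avoiding and $T$ is a summit of $\omega$, then $\omega^T$ is
self-avoiding and $T$ is a floor of $\omega^T$.
\end{lemma}

\begin{proof}
The heights of $\omega^T$ are at most $y_T$ before time $T$ and, by \eqref{eqn:flip},
at least $y_T$ afterwards. Each of these two parts is self-avoiding, and they can meet
only at height $y_T$. The flip does not move points at that height. Hence a meeting
point is common to $\omega[0,T]$ and $\omega[T,n]$, and so it is $\omega_T$.
\end{proof}

\subsection{Two flips at once}

\begin{lemma}\label{lem:square}
Let $\eta$ be a path with anchors $a$ and $b$, and let $a<s<t<b$. Suppose that $s$ is a
record of $\eta$ and $t$ is a floor of $\eta$. If $\eta$, $\eta^s$ and $\eta^t$ are
self-avoiding, then so is $\eta^{st}$.
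\end{lemma}

\begin{remark}
The picture to keep in mind is that $\eta$ cuts a vertical strip in two. The mirror
image of the part before time $s$ lies above the cut, and the mirror image of the part
after time $t$ lies below it. The small displacement in the proof takes care of
contacts along the two mirrors.
\end{remark}

\begin{proof}[Proof of Lemma~\ref{lem:square}]
Let $x_i$ and $y_i$ refer to $\eta$. Replacing $v$ by $-v$ if necessary, assume that
$x_a$ is the minimum of the shadow and $x_b$ the maximum. Put $A=\eta[0,s]$,
$B=\eta[s,t]$ and $C=\eta[t,n]$. Let $A'$ be the mirror image of $A$ in the horizontal
line through $\eta_s$, and let $C'$ be the mirror image of $C$ in the horizontal line
through $\eta_t$. Up to isometries of the plane, $\eta^s$, $\eta^t$ and $\eta^{st}$ are
the concatenations $A'BC$, $ABC'$ and $A'BC'$. Therefore
\begin{equation}\label{eqn:disjoint}
  A'\cap(B\cup C)=\{\eta_s\}\quad\text{and}\quad C'\cap(A\cup B)=\{\eta_t\},
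\end{equation}
and it remains to show that $A'$ and $C'$ are disjoint.

Suppose that $z\in A'\cap C'$. Since $\eta_s$ and $\eta_t$ are distinct points of $B$,
\eqref{eqn:disjoint} shows that $z$ is neither of them. Let $p\in A'$ be the mirror
image of $\eta_a$, and let $q\in C'$ be the mirror image of $\eta_b$. Let $\Lambda_1$
be the part of $A'$ from $p$ to $z$, let $\Lambda_2$ be the part of $C'$ from $z$ to
$q$, and let $\Lambda$ be $\Lambda_1$ followed by $\Lambda_2$. The point $\eta_s$ is an
end of the simple curve $A'$. It differs from $z$, and it differs from $p$ because
$a<s$. Hence $\eta_s\notin\Lambda_1$, and in the same way $\eta_t\notin\Lambda_2$. By
\eqref{eqn:disjoint},
\begin{equation}\label{eqn:Lambda}
  \Lambda_1\cap(B\cup C)=\emptyset\quad\text{and}\quad\Lambda_2\cap(A\cup B)=\emptyset .
\end{equation}

For $\varepsilon>0$, let $\Gamma$ be the curve made of
\[
  \eta[a,s]-\varepsilon u,\qquad B,\qquad \eta[t,b]+\varepsilon u,
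\]
joined in that order by two vertical segments of length $\varepsilon$. Since $s$ is a
record, the first of these pieces lies strictly below height $y_s$, while $\Lambda_1$
lies at or above that height. The rest of $\Gamma$ is within distance $\varepsilon$ of
$B\cup C$. By \eqref{eqn:Lambda} and compactness, $\Gamma$ misses $\Lambda_1$ when
$\varepsilon$ is small. Similarly, since $t$ is a floor, the last piece of $\Gamma$
lies strictly above height $y_t$, while $\Lambda_2$ lies at or below that height. The
rest of $\Gamma$ is within distance $\varepsilon$ of $A\cup B$. We may therefore fix
$\varepsilon$ so that $\Gamma\cap\Lambda=\emptyset$.

Both $\Gamma$ and $\Lambda$ lie in the strip $x_a\le x\le x_b$ and run from its left
edge to its right edge. On the left edge, $\Lambda$ starts strictly above $\Gamma$,
because $p$ has height at least $y_s$ and $y_a-\varepsilon<y_s$. On the right edge,
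$\Lambda$ ends strictly below $\Gamma$, because $q$ has height at most $y_t$ and
$y_b+\varepsilon>y_t$. Extend both ends of $\Gamma$ horizontally out of the strip by
two units. Extend both ends of $\Lambda$ horizontally out of the strip by one unit, and
then continue far upward on the left and far downward on the right. The extended
curves are still disjoint. One crosses a large rectangle from left to right and the
other crosses it from top to bottom, which contradicts the crossing property.
\end{proof}

\section{A greedy pairing that gives a reflection principle}\label{sec:pairing}

Fix a shadow, anchors $a<b$ for that shadow, and a real number $\ell$. Let $F$ be the
set of walks in $W_n$ with that shadow. Let $F^*$ be the set of walks in $F$ that have
a summit $T$ with $a<T<b$ and $y_T\ge\ell$.

\begin{proposition}\label{prop:reflection}
There is an injection $\Phi:F^*\to F$ such that, for each $\omega\in F^*$,
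\[
  \Phi(\omega)=\omega^s\quad\text{for some $s=s(\omega)$ with $a<s<b$ and
  $\omega_s\cdot u\ge\ell$.}
\]
\end{proposition}

\begin{remark}
It is tempting to flip at the first record at height at least $\ell$ where the flip is
legal. The trouble is that the flipped walk may have a still earlier legal flip, so the
rule need not undo itself. We let the walks compete for partners instead, with earlier
flips having priority.
\end{remark}

\begin{proof}[Proof of Proposition~\ref{prop:reflection}]
Say that $s$ is \emph{admissible} for $\omega\in F$ if $a<s<b$, the time $s$ is a
record of $\omega$ at height at least $\ell$, and $\omega^s$ is self-avoiding. In that
case $\omega^s\in F$, and $s$ is also admissible for $\omega^s$.

We pair walks in stages $s=a+1,\dots,b-1$. At stage $s$, pair $\omega$ with $\omega^s$
whenever $s$ is admissible for $\omega$ and neither walk was paired at an earlier
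stage. If $\omega^s=\omega$, the walk is paired with itself. The flip at $s$ is an
involution, so different pairs formed at one stage are disjoint. Let $m(\omega)$ be the
stage at which $\omega$ is paired, with $m(\omega)=\infty$ if there is none. The
construction gives
\begin{align}
  m(\omega)=s<\infty\quad&\Longrightarrow\quad
    \text{$s$ is admissible for $\omega$, and $m(\omega^s)=s$,}\label{eqn:partner}\\
  \text{$s$ admissible for $\omega$ and $m(\omega)>s$}\quad&\Longrightarrow\quad
    m(\omega^s)<s.\label{eqn:taken}
\end{align}
Sending each paired walk to its partner is injective. Thus it suffices to prove that
every walk in $F^*$ is paired.

Fix $T$ with $a<T<b$. Let $G$ be the set of $\eta\in F$ such that $T$ is a floor of
$\eta$ and $\eta^T$ is self-avoiding. We claim that
\begin{equation}\label{eqn:claim}
  \eta\in G\ \text{ and }\ m(\eta)<T\quad\Longrightarrow\quad m(\eta^T)\le m(\eta).
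\end{equation}
If not, take a counterexample $\eta$ for which $s=m(\eta)$ is as small as possible. So
$s<T$ and $m(\eta^T)>s$. By \eqref{eqn:partner}, $s$ is admissible for $\eta$.
Lemma~\ref{lem:square} with $t=T$ now shows that
\[
  \zeta=\eta^{sT}
\]
is self-avoiding. The walks $\eta^T$ and $\eta$ agree through time $s$, and
$(\eta^T)^s=\zeta$. Hence $s$ is admissible for $\eta^T$, and \eqref{eqn:taken} gives
$m(\zeta)<s$.

The steps of $\zeta$ after time $T$ are those of $\eta$, so $T$ is a floor of $\zeta$.
Also, $\zeta^T=\eta^s$ is self-avoiding. Thus $\zeta\in G$. By \eqref{eqn:partner},
\[
  m(\zeta^T)=m(\eta^s)=s>m(\zeta).
\]
So $\zeta$ is a counterexample with a smaller value of $m$. This contradiction proves
\eqref{eqn:claim}.

Now let $\omega\in F^*$, and let $T$ be a summit as in the definition of $F^*$. By
Lemma~\ref{lem:unfold}, $T$ is admissible for $\omega$, and $\omega^T$ belongs to the
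set $G$ defined by this $T$. If $m(\omega)>T$, then $m(\omega^T)<T$ by
\eqref{eqn:taken}, and \eqref{eqn:claim} gives $m(\omega)\le m(\omega^T)<T$, which is
absurd. Therefore $m(\omega)\le T$, and $\omega$ is paired.
\end{proof}

\section{Examples}\label{sec:examples}

We begin with two families in which the first and last times are anchors, so that
Proposition~\ref{prop:reflection} applies directly. In both, $u=(0,1)$ and $v=(1,0)$.
We then turn to the uniform walk. The four lattice steps are written
$\mathsf N,\mathsf S,\mathsf E,\mathsf W$.

\subsection{Staircases}\label{sec:staircase}

Let $n=2j$, and consider the $j-1$ walks
\[
  (\mathsf{EN})^k(\mathsf{ES})^{j-k}\qquad\text{for $1\le k\le j-1$.}
\]
Flipping at a summit sends all of them to the single walk $(\mathsf{EN})^j$. With
anchors $0$ and $n$ and with $\ell=1$, the greedy pairing flips each of them at time
$2$. The images $\mathsf{EN}(\mathsf{ES})^{k-1}(\mathsf{EN})^{j-k}$ are distinct.
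Every path with this shadow is self-avoiding, and on these walks the pairing reduces to
the classical reflection principle.

\subsection{Bridges}

A walk in $W_n$ is a \emph{bridge} if $0<x_i\le x_n$ for $1\le i\le n$. Let $\Q_n$ be
the uniform distribution on bridges.

\begin{proposition}\label{prop:bridges}
For every $n\ge1$ and $\ell>0$,
\begin{equation}\label{eqn:bridges}
  \Q_n\Bigl\{\max_{0\le i\le n}y_i\ge\ell\Bigr\}\ \le\ \Q_n\{y_n\ge\ell\}+\Q_n\{y_n>\ell\}.
\end{equation}
The same inequality holds conditionally on the shadow.
\end{proposition}

\begin{remark}
For simple random walk and a positive integer $\ell$, the two sides of
\eqref{eqn:bridges} are equal.
\end{remark}

\begin{proof}[Proof of Proposition~\ref{prop:bridges}]
Whether a self-avoiding walk is a bridge depends only on its shadow. Fix such a shadow,
and take $a=0$ and $b=n$. A walk with $\max_i y_i\ge\ell>y_n$ has no summit at time $0$
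or $n$, so it belongs to $F^*$. By \eqref{eqn:flip}, its image under $\Phi$ ends at
height at least $2\ell-y_n>\ell$. This proves the conditional inequality, and averaging
over shadows gives \eqref{eqn:bridges}.
\end{proof}

\subsection{The uniform walk: the main result}\label{sec:uniform}

Write $\rho(\omega)=\max_i|\omega_i|$ and $\diam\omega=\max_{i,j}|\omega_i-\omega_j|$.

\begin{theorem}\label{thm:main}
For the uniform self-avoiding walk on $\ZZ^2$, every $n\ge1$ and every $r>0$,
\[
  \P_n\{\rho\ge7r\}\ \le\ 45\,\P_n\{|\omega_n|\ge r\}.
\]
\end{theorem}

\begin{corollary}\label{cor:main}
For every $n\ge1$,
\begin{equation}\label{eqn:diffusive}
  \P_n\Bigl\{|\omega_n|\ge\frac{\sqrt n}{20}\Bigr\}\ge\frac1{45}
  \qquad\text{and}\qquad
  \E_n|\omega_n|^2\ge\frac{n}{18000}.
\end{equation}
Moreover, for every $p>0$,
\begin{equation}\label{eqn:moments}
  \E_n|\omega_n|^p\ \le\ \E_n(\diam\omega)^p\ \le\ 45\cdot14^p\;\E_n|\omega_n|^p .
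\end{equation}
\end{corollary}

A general walk need not have its summit between two anchors. However, there are eight
directions to choose from. We will see that, for a walk with $\rho\ge7r$ that ends near
the origin, either one of these directions is suitable or one preliminary flip deals
with the walk. The proofs occupy the next three subsections.

\subsubsection{The order in which the extremes are visited.}

For $\omega\in W_n$ and a direction $u$, let
\[
  h_u=\max_{0\le i\le n}\omega_i\cdot u\ \ge0,
\]
and let $t_u$ be the first time at which this maximum is attained. Let $I_u=I_{-u}$ be
the closed interval with endpoints $t_u$ and $t_{-u}$. Call $u$ \emph{good} for
$\omega$ if $t_u$ lies in the interior of $I_v$, where $v$ is either direction
perpendicular to $u$.

The interval $I_v$ is determined by the shadow $(\omega_i\cdot v)_{0\le i\le n}$, and
its endpoints are anchors whenever they are distinct. Apply
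Proposition~\ref{prop:reflection} to each shadow with these anchors. Since flips
preserve the shadow, the resulting maps combine to give, for every direction $u$ and
every real $\ell$, an injection
\begin{equation}\label{eqn:Phi}
  \Phi_{u,\ell}:\{\omega\in W_n:\ \text{$u$ is good and $h_u\ge\ell$}\}\longrightarrow W_n .
\end{equation}
It flips $\omega$ at a time $s$ in the interior of $I_v$ with $\omega_s\cdot u\ge\ell$.

\begin{lemma}\label{lem:order}
Let $\omega\in W_n$, and let $u$ and $v$ be perpendicular directions.
\begin{enumerate}
\item[(i)] The intervals $I_u$ and $I_v$ intersect.
\item[(ii)] If $0<t_u<n$, then $t_u\ne t_v$ and $t_u\ne t_{-v}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the smallest rectangle that contains $\omega$ and has sides parallel to $u$
and $v$. The part of $\omega$ traced during $I_u$ joins one pair of opposite sides, and
the part traced during $I_v$ joins the other pair. These parts meet by the crossing
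property. Since $\omega$ is a simple curve, (i) follows.

For (ii), suppose that $0<t_u=t_v<n$. Both maxima are attained for the first time at
$t_u$, so the step arriving there has positive inner product with both $u$ and $v$.
This is possible only if $u$ and $v$ are diagonal. The lattice steps are then
$(\pm u\pm v)/\sqrt2$, and the arriving step is $(u+v)/\sqrt2$. The next step has
nonpositive inner product with both $u$ and $v$, so it is $-(u+v)/\sqrt2$. This
contradicts self-avoidance. The same argument applies with $-v$ in place of $v$.
\end{proof}

\subsubsection{Walks with a direction that is both far and good.}

Fix $r>0$, and call a direction $u$ \emph{far} for $\omega$ if $h_u\ge r$. Define
\begin{align*}
  D&=\{\omega\in W_n:\ |\omega_n|\ge r\},\\
  H&=D\cup\{\omega\in W_n:\ \text{some direction is both far and good for $\omega$}\}.
\end{align*}

\begin{lemma}\label{lem:H}
We have $\P_n(H)\le5\,\P_n(D)$.
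\end{lemma}

\begin{proof}
If $\omega\notin D$ and $u$ is far and good, then \eqref{eqn:flip} shows that the
endpoint of $\Phi_{u,r}(\omega)$ has inner product with $u$ at least
$2r-\omega_n\cdot u>r$. Hence
\[
  \P_n(H\setminus D)\ \le\ \sum_u\P_n\{\omega_n\cdot u>r\}\ \le\ 4\,\P_n(D),
\]
because a vector has positive inner product with at most four of the eight directions.
\end{proof}

\begin{lemma}\label{lem:twofar}
Let $u$ and $v$ be perpendicular directions.
\begin{enumerate}
\item[(i)] If $\omega\in W_n\setminus H$ and both $u$ and $v$ are far, then $-u$ and
$-v$ are good, and $t_{-u}$ and $t_{-v}$ lie strictly between $t_u$ and $t_v$.
\item[(ii)] If $u$, $-u$ and $v$ are all far for $\omega\in W_n$, then $\omega\in H$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), both $\omega_0$ and $\omega_n$ have norm less than $r$, so $t_u$ and $t_v$ lie
strictly between $0$ and $n$. Neither $u$ nor $v$ is good, since $\omega\notin H$.
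Together with Lemma~\ref{lem:order}(ii), this gives $t_u\notin I_v$ and
$t_v\notin I_u$. By symmetry, assume that $t_u<t_v$. Then $I_v\subset(t_u,n]$ and
$I_u\subset[0,t_v)$. By Lemma~\ref{lem:order}(i), the two intervals have a common point
$t$. It satisfies $t_u<t<t_v$, and therefore $t_{-v}\le t\le t_{-u}$. In particular
$0<t_{-u}<n$, so Lemma~\ref{lem:order}(ii) excludes $t_{-v}=t_{-u}$. Thus
\[
  t_u<t_{-v}<t_{-u}<t_v,
\]
which proves (i).

If the walk in (ii) were not in $H$, then (i) would make the far direction $-u$ good.
That would put the walk in $H$ after all.
\end{proof}

\subsubsection{One preliminary flip handles the remaining walks.}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\omega\in W_n\setminus H$ have a vertex $z$ with $|z|\ge7r$. We show that one of
the eight injections in \eqref{eqn:Phi} with $\ell=0$ maps $\omega$ into $H$.

Choose a direction $w$ making an angle of at most $\pi/8$ with $z$. Let $u$ and $v$ be
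the two directions making an angle $\pi/4$ with $w$. Then $u$ and $v$ are
perpendicular, and
\[
  \min(h_u,h_v,h_w)\ \ge\ 7r\cos(3\pi/8)\ >\ 2.6\,r\ >\ (1+\sqrt2)\,r .
\]
In particular, $u$, $v$ and $w$ are far. The directions perpendicular to $w$ are
$\pm(v-u)/\sqrt2$, and by Lemma~\ref{lem:twofar}(ii) they are not both far.
Interchanging $u$ and $v$ if necessary, assume that $(v-u)/\sqrt2$ is not far. This
means that $\omega_i\cdot u>\omega_i\cdot v-\sqrt2\,r$ for every $i$. Taking $i=t_v$,
and recalling that $h_u>r$, we obtain
\begin{equation}\label{eqn:twopoints}
  \omega_{t_v}\cdot u>r\qquad\text{and}\qquad\omega_{t_u}\cdot u>r .
\end{equation}

By Lemma~\ref{lem:twofar}(i), the direction $-u$ is good, and the interior of $I_v$
lies strictly between $t_u$ and $t_v$. Since $h_{-u}\ge0$, the walk
$\eta=\Phi_{-u,0}(\omega)$ is defined. It is the flip of $\omega$ at a time $s$ that
lies strictly between $t_u$ and $t_v$ and satisfies $\omega_s\cdot u\le0$.

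The earlier of the two vertices in \eqref{eqn:twopoints} is not moved by this flip, so
$u$ is far for $\eta$. If $i$ is the later of $t_u$ and $t_v$, then
\[
  \eta_i\cdot u=2\,\omega_s\cdot u-\omega_i\cdot u<-r,
\]
so $-u$ is far for $\eta$. The flip does not change inner products with $v$, so $v$ is
far for $\eta$ as well. Lemma~\ref{lem:twofar}(ii) gives $\eta\in H$.

Each of the eight maps is injective, so
$\P_n(\{\rho\ge7r\}\setminus H)\le8\,\P_n(H)$. By Lemma~\ref{lem:H},
\[
  \P_n\{\rho\ge7r\}\ \le\ 9\,\P_n(H)\ \le\ 45\,\P_n(D).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The $n+1$ vertices of $\omega$ are distinct lattice points in $[-\rho,\rho]^2$, and
$\rho\ge1$. Hence $n\le(2\rho+1)^2-1\le8\rho^2$, and every walk has
$\rho\ge\sqrt{n/8}\ge7\sqrt n/20$. Theorem~\ref{thm:main} with $r=\sqrt n/20$ gives the
first inequality in \eqref{eqn:diffusive}. The second follows because
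$45\cdot20^2=18000$.

Next, $|\omega_n|\le\diam\omega\le2\rho$. This gives the first inequality in
\eqref{eqn:moments}, and also
$\P_n\{\diam\omega\ge14r\}\le45\,\P_n\{|\omega_n|\ge r\}$. Multiplying by $pr^{p-1}$
and integrating over $r>0$ gives the second.
\end{proof}

\subsection{Stiff walks}

Give each walk in $W_n$ a probability proportional to $\lambda^{k}$, where $\lambda>0$
is fixed and $k$ is its number of turns. Put $\theta=\max(\lambda,1/\lambda)$. A flip
at time $s$ can create or destroy a turn only at time $s$, so each injection in
\eqref{eqn:Phi} changes probabilities by a factor of at most $\theta$. Consequently,
Lemma~\ref{lem:H} holds with $1+4\theta$ in place of $5$, and Theorem~\ref{thm:main}
holds with $(1+4\theta)(1+8\theta)$ in place of $45$. Thus \eqref{eqn:goal} holds for
every $\lambda$, with a constant that depends on $\lambda$.

\subsection{Three dimensions}

Lemma~\ref{lem:square} is false in $\ZZ^3$. Let $\mathsf U$ and $\mathsf D$ be the two
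steps in the third coordinate, and let flips interchange $\mathsf N$ and $\mathsf S$.
Take
\[
  \eta=\mathsf{WND}\;\mathsf{ENNE}\;\mathsf{UNW},\qquad a=1,\quad s=3,\quad t=7,\quad b=8 .
\]
The first coordinate is smallest at time $a$ and largest at time $b$. The time $s$ is a
record, $t$ is a floor, and $\eta$, $\eta^s$ and $\eta^t$ are self-avoiding. However,
$\eta^{st}=\mathsf{WND}\;\mathsf{ESSE}\;\mathsf{UNW}$ ends at the origin. Our argument
therefore gives nothing in dimensions three and four.

\section{Literature}\label{sec:literature}

Madras and Slade \cite{MadrasSlade} and Bauerschmidt, Duminil-Copin, Goodman and Slade
\cite{BDGS} give broad accounts of the self-avoiding walk, and both point out the lack
of a diffusive lower bound in low dimensions. The predicted order $n^{3/2}$ in the
plane is supported by the work of Nienhuis \cite{Nienhuis} and of Lawler, Schramm and
Werner \cite{LSW}. In five or more dimensions, Hara and Slade \cite{HaraSlade} prove
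that the mean-square displacement is asymptotically linear.

The closest earlier result is that of Madras \cite{Madras}, who proves a lower bound of
order $n^{4/(3d)}$ on $\ZZ^d$. He combines the observation that a self-avoiding walk
must reach distance of order $n^{1/d}$ with a reflection at an extreme point, and the
loss in his bound comes from the number of preimages of that reflection. Our proof has
the same starting point. What is new is that in the plane the reflection can be made
injective.

Reflection at an extreme point is due to Hammersley and Welsh \cite{HW}. Flips at
general times are among the moves of the pivot algorithm; see Madras and Sokal
\cite{MadrasSokal}. Building a matching by running through a list of involutions, and
pairing whatever is still unpaired, is a familiar device in topological combinatorics;
see Jonsson \cite{Jonsson}. The classical reflection principle can be found in Feller
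\cite[Chapter~III]{Feller}. Planarity is used in a different way by Lu \cite{Lu}, who
exploits the left--right order of neighboring branches of the Hammersley--Welsh
decomposition to improve the upper bound on the number of square-lattice walks.

Duminil-Copin, Glazman, Hammond and Manolescu \cite{DGHM} show that the probability of
ending at any given point tends to zero. In the opposite direction to ours,
Duminil-Copin and Hammond \cite{DH} prove that the walk is sub-ballistic, and Arik\"ok,
Panagiotis, Pischke and Powell \cite{APPP} make this quantitative. For the honeycomb
lattice, a recent preprint \cite{OpenAI} obtains the diameter exponent $3/4$; it
concerns that lattice only, and we make no use of it. On the square lattice,
\eqref{eqn:moments} shows that any further growth of the mean-square displacement can
be established by studying the diameter alone.

\end{document}
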